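# The second moment and non-vanishing of cubic Dirichlet L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally an asymptotic formula for the second moment of $L(1/2,\chi)$ over primitive cubic Dirichlet characters of conductor at most $Q$ and prime to 3. The best previous unconditional upper bound was $Q^{6/5+\varepsilon}$. We also prove that $\gg Q(\log Q)^{-\varepsilon}$ of these central values are non-zero, improving on $Q^{6/7-\varepsilon}$.

## 1. Introduction

Let $\mathcal C$ be the set of primitive Dirichlet characters of order 3. Write $q$ for the conductor of $\chi\in\mathcal C$, and let $\mathcal F\subset\mathcal C$ be the subset with $3\nmid q$. The number of $\chi\in\mathcal F$ with $q\le Q$ is asymptotic to $\kappa Q$, where
$$\kappa=\frac{\sqrt3}{2\pi}\prod_{p\equiv1\,(3)}\Big(1-\frac2{p(p+1)}\Big).$$

### Previous results

Baier and Young [BY] evaluated the first moment of this family. They also proved
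$$\sum_{\chi\in\mathcal F,\ q\le Q}|L(\tfrac12,\chi)|^2\ll Q^{6/5+\varepsilon},\qquad \#\{\chi\in\mathcal F:q\le Q,\ L(\tfrac12,\chi)\ne0\}\gg Q^{6/7-\varepsilon}.$$
To my knowledge these are still the best unconditional results. Gao and Zhao [GZ] proved that the second moment is $\gg Q\log Q$. Under the generalized Riemann hypothesis (GRH) they obtained a matching upper bound and a positive proportion of non-vanishing. I know of no earlier asymptotic formula for the second moment, even under GRH.

Hong found the secondary term of the first moment over function fields [H1], and then over $\mathbb Q$ under GRH [H2]. Second moments have been evaluated for cubic Hecke characters over fields containing the cube roots of unity [DDDS, DIPP, dF], and over function fields [GR]. Those results do not cover Dirichlet characters over $\mathbb Q$.

### New results

Put $\nu_p=p/(p+2)$ if $p\equiv1\pmod 3$, and $\nu_p=1$ otherwise. Let
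$$\mathfrak a=\prod_p\Big(1-\frac{1-\nu_p}{p}+\frac{2\nu_p}{p^{3/2}-1}\Big).$$
The following theorems are unconditional and hold for every $\varepsilon>0$.

**Theorem 1.** For $W\in C_c^\infty(0,\infty)$ and $Q\to\infty$,
$$\sum_{\chi\in\mathcal F}|L(\tfrac12,\chi)|^2\,W\Big(\frac qQ\Big)=\kappa\mathfrak a\,Q\log Q\int_0^\infty W(x)\,dx+O_{W,\varepsilon}\big(Q(\log Q)^{1/2+\varepsilon}\big).$$
By positivity it follows that $\sum_{\chi\in\mathcal F,\,q\le Q}|L(\frac12,\chi)|^2\sim\kappa\mathfrak a\,Q\log Q$.

**Theorem 2.** For large $Q$,
$$\#\{\chi\in\mathcal F:q\le Q,\ L(\tfrac12,\chi)\ne0\}\gg_\varepsilon Q(\log Q)^{-\varepsilon}.$$

The cyclic cubic field $K$ attached to $\chi$ has $\zeta_K(\frac12)=\zeta(\frac12)|L(\frac12,\chi)|^2$. So Theorem 1 also gives the mean of $\zeta_K(\frac12)$ over cyclic cubic fields unramified at 3. We do not obtain a power saving in Theorem 1, or a positive proportion in Theorem 2.

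Both theorems rest on a mean value estimate. Fix a real smooth function $G$ supported in $[-1,1]$ with $\int G^2=1$. Put $\langle t\rangle=1+|t|$ and
$$S(\chi;x,t)=\sum_{a\ge1}\chi(a)a^{-1/2-it}G(\log a-x).$$

**Theorem 3.** Uniformly in $Q\ge3$ and $x,t\in\mathbb R$,
$$\sum_{\chi\in\mathcal C,\ q\le Q}|S(\chi;x,t)|^2\ll_\varepsilon Q(\log Q)^\varepsilon\langle t\rangle^{16}.$$

### Method

We use the key idea of Hong [H1]. After dualizing, one sums over the variables introduced by Möbius inversion before taking absolute values. Cubic symbols and normalized Gauss sums attached to rational integers are trivial, so this produces a quotient of Dirichlet L-functions. In our problem the quotient is
$$\frac{L(w_1,\chi)L(w_2,\bar\chi)}{L(2w_1,\bar\chi)L(2w_2,\chi)\zeta(w_1+w_2)}.$$
Hong controls the denominator by the Riemann hypothesis. Here a zero-density estimate suffices (Section 3). Estimating the three Möbius sums trivially would lose $(\log Q)^3$, which is more than the whole main term.

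We combine this with a recursion modelled on X. Li's work on quadratic twists [Li], which enlarges the family as in Heath-Brown [HB]. Li also uses cancellation coming from reciprocal L-functions. There they are fixed, whereas ours vary with the character. The truncation in Section 8 follows Soundararajan and Young [SY], and the truncated exponentials follow Radziwiłł and Soundararajan [RS].

Throughout, $\tau$ is the divisor function, and $\varepsilon>0$ is small and may be rescaled. A sum over $q\le Y$ runs over the $\chi\in\mathcal C$ of conductor at most $Y$.

## 2. Preliminaries

### Residue symbols

Let $\omega=e^{2\pi i/3}$ and $\mathcal O=\mathbb Z[\omega]$, with norm $N$ and cubic symbol $(\frac{\cdot}{\cdot})$. Call $n$ *primary* if $n\equiv\pm1\pmod3$, and then put $\chi_n(a)=(\frac an)$ for $a\in\mathbb Z$. We use the following standard facts; see [BY, §2.1].

* $\mathcal F$ consists of the $\chi_n$ with $n\neq\pm1$ primary and $N(n)$ squarefree. The conductor is $N(n)$, and $n$ is determined up to sign.
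* Let $\xi(a)=(\frac\omega a)$, a cubic character modulo 9, and let $\xi^0=1$. Each member of $\mathcal C\cup\{1\}$ is uniquely $\xi^\iota\chi$ with $\iota\in\{0,1,2\}$ and $\chi\in\mathcal F\cup\{1\}$. All these characters are even.
* If $3\nmid a$ then $\chi_n(a)=(\frac na)$. The map $n\mapsto\chi_n(3)$ is a character of order 3 on the primary classes modulo 9.

For coprime rational integers $d,a$ with $3\nmid a$, the symbol $(\frac da)$ equals its complex conjugate. Hence
$$\Big(\frac da\Big)=1,\qquad\text{and consequently}\qquad\Big(\frac{\sqrt{-3}}a\Big)=1.\tag{2.1}$$

Every non-zero $k\in\mathcal O$ factors uniquely as
$$k=\pm\,\omega^\iota(\sqrt{-3})^j\,d\,n_1n_2^2n_3^3 .$$
Here $d=d(k)$ is the largest rational integer dividing $k$, $j\in\{0,1\}$, $n_1\equiv n_2\equiv n_3\equiv1\pmod 3$, and $N(n_1n_2)$ is squarefree. Put
$$\chi_k^*=\xi^\iota\chi_{n_1\bar n_2}\in\mathcal C\cup\{1\},\qquad s(k)=dN(n_3),\qquad l(k)=N(n_2).$$
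By (2.1),
$$\Big(\frac ka\Big)=\chi_k^*(a)\mathbf 1_{(a,s(k))=1}\quad(3\nmid a),\qquad \chi_n(a)=\chi_n^*(a)\mathbf 1_{(a,s(n))=1}\quad(n\text{ primary}).\tag{2.2}$$
We have $\chi_k^*=1$ exactly when $k=\pm(\sqrt{-3})^jdn_3^3$.

**Lemma 4.** Let $K\ge1$, and let $\alpha:\mathcal C\to[0,\infty)$ satisfy $\sum_{q\le Y}\alpha(\chi)\le Y$ for all $0<Y\le9K$. Then
$$\sum_{\substack{0<N(k)\le K\\ \chi_k^*\ne1}}s(k)^{3/4}l(k)^\eta\alpha(\chi_k^*)\ll\begin{cases}K(\log\log100K)^4,&\eta=0,\\ K\exp\big(O_\eta((\log9K)^{2\eta})\big),&0<\eta\le\frac14.\end{cases}$$

*Proof.* Let $y\ge4$ and $0<\rho<1$. An integer $q\le e^y$ has at most $2y$ prime factors, so $\sum_{p\mid q}p^{\rho-1}\le\sum_{p\le y}p^{\rho-1}+2y^\rho$. Therefore
$$D:=\max_{q\le e^y}\exp\Big(\sum_{p\mid q}p^{\rho-1}\Big)\ll\begin{cases}(\log y)^3,&\rho\le1/\log y,\\ \exp(O_\rho(y^\rho)),&\rho\text{ fixed}.\end{cases}\tag{2.3}$$
Take $y=\log100K$. An integer $q\le 9K$ has at most $(2L)^{1-\rho}D$ squarefree divisors below $2L$.

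The data $(\chi_k^*,l,d,n_3)$ determine $k$ up to four choices. If $q$ is the conductor of $\chi_k^*$, then $l\mid q$ and $N(k)\ge d^2N(n_3)^3lq/9$. So for fixed $d$ and $n_3$, the terms with $L\le l<2L$ contribute
$$\ll KD\,d^{-5/4}N(n_3)^{-9/4}L^{\eta-\rho}.$$
Sum over $d$, $n_3$ and dyadic $L$. Take $\rho=1/\log y$ if $\eta=0$, and $\rho=2\eta$ otherwise. ∎

### Smooth weights

For smooth $f$, let $\|f\|_x$ be the maximum of $|f^{(j)}(y)|$ over $0\le j\le30$ and $|y-x|\le1$. Write $f(y)=\int f(y)G(y-x)^2dx$, and apply Fourier inversion to $y\mapsto f(y)G(y-x)$. If $\|f\|_x=O(e^{-x})$ as $x\to+\infty$, this gives
$$\sum_a\frac{\chi(a)f(\log a)}{a^{1/2+it}}\ll\iint\|f\|_x\,\langle\theta\rangle^{-30}\,|S(\chi;x,t+\theta)|\,dx\,d\theta .\tag{2.4}$$
The same argument works in two variables, with 30 derivatives in each.

For $f$ on $\mathbb R^2$ and real $t_1,t_2$, put
$$B_f(\chi)=\sum_{a,b\ge1}\frac{\chi(a)\bar\chi(b)}{a^{1/2+it_1}b^{1/2-it_2}}f(\log a,\log b),\qquad T=\max(\langle t_1\rangle,\langle t_2\rangle).\tag{2.5}$$
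A *box weight* with centre $(x_1,x_2)$ is a smooth $f$ supported in $[x_1-1,x_1+1]\times[x_2-1,x_2+1]$ whose derivatives of orders $0$ to $100$ are bounded by 1. Its *length* is $M=e^{x_1+x_2}$.

Fourier inversion and the convexity bound for $L(\frac12+it,\chi)$ give
$$S(\chi;x,t)\ll(q\langle t\rangle)^{1/3}\qquad(\chi\in\mathcal C).\tag{2.6}$$
So for each $Q_0\ge3$ there is a least finite $\mathfrak L=\mathfrak L(Q_0)\ge1$ such that
$$\sum_{q\le Y}|S(\chi;x,t)|^2\le\mathfrak L\,Y\Big(1+\frac Y{Q_0}\Big)\langle t\rangle^{16}\qquad\text{for all }Y\ge1,\ x,t\in\mathbb R.\tag{2.7}$$
In Sections 3–5 no implied constant depends on $Q_0$.

## 3. Summing over the Möbius variables

For $z\ge0$ put $m_\chi(z)=e^{-z}\sum_{c\le e^z}\mu(c)\chi(c)$. Always $|m_\chi(z)|\le1$. The prime number theorem gives $m_1(z)\ll z^{-2}$.

Call $\chi\in\mathcal C$ *good* if $L(\sigma+it,\chi)\ne0$ for $\sigma\ge0.99$ and $|t|\le3q$, and *bad* otherwise. This notion is invariant under conjugation.

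Montgomery's theorem [Mo, Theorem 12.2] concerns all primitive characters of conductor at most $Y$. For $\sigma\ge4/5$, it bounds the total number of zeros with real part at least $\sigma$ and height at most $V$ by $O((Y^2V)^{2(1-\sigma)/\sigma}(\log YV)^{14})$. Hence there are $O(Y^{1/10})$ bad characters with $q\le Y$.

**Lemma 5.** For $\chi\in\mathcal C$ we have $m_\chi(z)\ll z^{-2}$ when $z\ge(\log q)^2$. If $\chi$ is good, then $m_\chi(z)\ll_\varepsilon z^{-2}$ when $z\ge(\log q)^\varepsilon$.

*Proof.* Since $\chi$ is not real, it has no exceptional zero. Perron's formula and the classical bounds in the zero-free region [MV, Theorem 11.4] give $m_\chi(z)\ll e^{-c\sqrt z}$ for $z\ge(\log q)^2$.

Let $\chi$ be good. We use Littlewood's argument. The Borel–Carathéodory theorem gives $\log L(s,\chi)\ll\log q$ on the discs $|s-2-it|\le1.005$ with $|t|\le q$. On the concentric discs of radius $1-\delta$ we have $\log L\ll_\delta1$. For $\delta=\delta(\varepsilon)$ small enough, the three circles theorem then gives $\log L\ll(\log q)^{\varepsilon/2}$ on the discs of radius $1+\delta$.

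Apply Perron's formula at height $q$ and move the contour to $\Re s=1-\delta$. For $(\log q)^\varepsilon\le z\le(\log q)^2$ this gives
$$m_\chi(z)\ll\exp\big(O((\log q)^{\varepsilon/2})\big)\big(e^{-\delta z}+q^{-1}\big)\ll z^{-2}.\qquad∎$$

Fix a centre $x=(x_1,x_2)$ and $t_1,t_2$. For $\chi\in\mathcal C$ define
$$B^*(\chi)=\sup\ r^{-1/10}\Big|\sum_{(ab,r)=1}\frac{\vartheta(ab)\chi(a)\bar\chi(b)}{a^{1/2+it_1}b^{1/2-it_2}}f(\log a,\log b)\Big|.$$
The supremum is over integers $r\ge1$, over $\vartheta\in\{1,\mu^2\}$, and over box weights $f$ with centre $x$.

**Proposition 6.** For $Y\ge1$,
$$\sum_{q\le Y}B^*(\chi)\ll_\varepsilon\mathfrak L\,T^{19}\,Y(1+Y/Q_0)(\log2Y)^\varepsilon .$$

*Proof.* First take $\vartheta=\mu^2$. Put $A_p=\chi(p)p^{-w_1}$ and $B_p=\bar\chi(p)p^{-w_2}$. The Dirichlet series in $a,b$ is
$$\prod_{p\nmid r}(1+A_p+B_p)=\frac{L(w_1,\chi)L(w_2,\bar\chi)}{L(2w_1,\bar\chi)L(2w_2,\chi)\zeta(w_1+w_2)}\sum_{e_1,e_2}\frac{h(e_1,e_2)}{e_1^{w_1}e_2^{w_2}},\tag{3.1}$$
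and this defines $h$. For $p\nmid rq$, the Euler factor of the last series is
$$\frac{(1+A_p+B_p)(1-A_p)(1-B_p)}{(1-A_p^2)(1-B_p^2)(1-A_pB_p)}=1+(\text{terms of degree at least }3).$$
For $p\mid r$ with $p\nmid q$, the factor $1+A_p+B_p$ is omitted. For $p\mid q$, the Euler factor is $(1-p^{-w_1-w_2})^{-1}$. With $\rho=1/(10\log\log100Y)$ and $q\le Y$, (2.3) therefore gives
$$\sum_{e_1,e_2}|h(e_1,e_2)|(e_1e_2)^{-1/2+\rho}\ll r^{1/10}(\log\log100Y)^3 .$$
Define
$$f_1(y)=\sum_{e_1,e_2}\frac{h(e_1,e_2)}{e_1^{1/2+it_1}e_2^{1/2-it_2}}f(y_1+\log e_1,y_2+\log e_2).$$
Its derivatives of order at most 100 are $\ll r^{1/10}(\log\log100Y)^3e^{-\rho|y-x|}$.

By (3.1), the sum to be estimated equals $B_{f_2}(\chi)$, where
$$f_2(y)=\sum_{c_1,c_2,c_3}\frac{\mu(c_1)\bar\chi(c_1)}{c_1^{1+2it_1}}\,\frac{\mu(c_2)\chi(c_2)}{c_2^{1-2it_2}}\,\frac{\mu(c_3)}{c_3^{1+it_1-it_2}}\,f_1\big(y_1+\log c_1^2c_3,\ y_2+\log c_2^2c_3\big).$$
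We carry out these three sums before taking absolute values. For smooth $g$ vanishing at large arguments, partial summation gives
$$\sum_c\frac{\mu(c)\chi(c)}c\,g(\log c)=\int_0^\infty m_\chi(z)\big(g(z)-g'(z)\big)\,dz .$$
Apply this three times, putting the imaginary powers into $g$. Each application costs one derivative of $f_1$ and a factor $O(T)$.

Let $m(z)=1$ for $z\le z_0$ and $m(z)=z^{-2}$ for $z>z_0$. Here $z_0=(\log3Y)^\varepsilon$ for good $\chi$, and $z_0=(\log3Y)^2$ for bad $\chi$. By Lemma 5, the derivatives of $f_2$ of order at most 60 are $\ll r^{1/10}T^3E(y)$, where
$$E(y)=(\log\log100Y)^3\int_{[0,\infty)^3}m(z_1)m(z_2)m(z_3)\,e^{-\rho|y+(2z_1+z_3,\,2z_2+z_3)-x|}\,dz .$$
The function $E$ depends on $\chi$ only through $z_0$. It changes by a bounded factor under bounded shifts, and $\int E\ll z_0^3(\log\log100Y)^5$. The two-variable form of (2.4) gives
$$r^{-1/10}|B_{f_2}(\chi)|\ll T^3\iint E(y)\prod_{j=1}^2\langle\theta_j\rangle^{-30}|S(\chi;y_j,t_j+\theta_j)|\,dy\,d\theta .$$
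The right side does not depend on $r$ or $f$.

Sum it over good $\chi$ using Cauchy–Schwarz and (2.7). This gives the stated bound. By (2.6), the bad $\chi$ contribute $\ll T^4Y^{1/10+2/3+\varepsilon}$, which is acceptable.

For $\vartheta=1$ the Dirichlet series is $L(w_1,\chi)L(w_2,\bar\chi)\prod_{p\mid r}(1-A_p)(1-B_p)$. The same proof applies, with $h$ the coefficients of this finite product and $f_2=f_1$. ∎

## 4. Poisson summation

A function $\varphi$ on $\mathcal O/m\mathcal O$, with $m\in\mathbb N$, is *homogeneous* if $\varphi(dn)=\varphi(n)$ for all $d\in\mathbb Z$ prime to $m$. We write $\operatorname{Mean}\varphi$ for its average over a period.

Let $[z,z']$ be the determinant of $z,z'\in\mathbb C$ in the real basis $1,\omega$. Give $\mathbb C$ the measure for which $\mathcal O$ has covolume 1. Put $e(x)=e^{2\pi ix}$ and, for a Schwartz function $F$ on $\mathbb C$,
$$\hat\varphi(k)=\frac1m\sum_{n\bmod m}\varphi(n)e\Big(\frac{[n,k]}m\Big),\qquad\hat F(z')=\int F(z)e(-[z,z'])\,dz.$$
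Poisson summation reads
$$\sum_{n\in\mathcal O}\varphi(n)F\Big(\frac n{\sqrt X}\Big)=\frac Xm\sum_{k\in\mathcal O}\hat\varphi(k)\hat F\Big(\frac{k\sqrt X}m\Big).\tag{4.1}$$
For homogeneous functions with coprime periods, the Chinese remainder theorem gives $\widehat{\varphi_1\varphi_2}=\hat\varphi_1\hat\varphi_2$.

Let $\varphi$ be homogeneous modulo a prime $p\neq3$, with $\varphi(0)=0$. Let $\Sigma$ be the sum of its values on the $p+1$ punctured lines through the origin of $\mathcal O/p\mathcal O$. Summing line by line gives
$$\hat\varphi(k)=\varphi(k)-\Sigma/p\quad(p\nmid k),\qquad\hat\varphi(0)=(1-1/p)\Sigma .\tag{4.2}$$
If $|\varphi|\le1$, these values are at most $2$ and $p$ in modulus, respectively. By (2.1), the function $n\mapsto(\frac np)$ is homogeneous. It has $\Sigma=0$, so it equals its own transform.

**Proposition 7.** Let $9\mid R$. Let $\Phi$ be homogeneous modulo $R$ and supported on primary elements, with $|\Phi|\le1$. Let $X\ge1$ and $\iota\in\{0,1,2\}$, and let $f$ be a box weight of length $M$ with $M^2\le XQ_0$. Then
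$$\begin{aligned}\sum_n\Phi(n)B_f(\xi^\iota\chi_n)F\Big(\frac n{\sqrt X}\Big)={}&X\hat F(0)\operatorname{Mean}\big[\Phi(n)B_f(\xi^\iota\chi_n)\big]\\&+O_{F,\varepsilon}\Big(R^8\big(\sqrt{XM}+\mathfrak L\,T^{19}(\log Q_0)^\varepsilon M\big)\Big).\end{aligned}$$

*Proof.* In (2.5) write $a=a_0a_1$ and $b=b_0b_1$, where $a_1b_1$ is the product of the primes $p\nmid R$ with $p\,\|\,ab$. Let $r_0$ be the product of the primes $p\nmid R$ dividing $a_0b_0$. Then $r_0^2\mid a_0b_0$. Put $R_0=Rr_0$. For fixed $a_0,b_0$, the only conditions on $a_1,b_1$ are that $a_1b_1$ is squarefree and prime to $R_0$.

The function $\Phi_0(n)=\Phi(n)\chi_n(a_0)\bar\chi_n(b_0)$ is a product of a homogeneous function modulo $R$ and positive powers of $(\frac np)$ for $p\mid r_0$. By (4.2),
$$|\hat\Phi_0(k)|\le R\,\tau(r_0)\gcd(d(k),r_0)\qquad(k\ne0).$$
Moreover, the transform of $\Phi_0(n)(\frac n{a_1})\overline{(\frac n{b_1})}$ modulo $R_0a_1b_1$ is $\hat\Phi_0(k)(\frac k{a_1})\overline{(\frac k{b_1})}$.

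Apply (4.1). The terms with $k=0$ give the main term. In the other terms, absorb $\xi^\iota$ by renaming $\omega^\iota k$ as $k$. This preserves $N(k)$ and $d(k)$. Put
$$M_1=\frac M{a_0b_0},\qquad K=\frac{(R_0M_1)^2}X\le R^2Q_0 .$$
By (2.2), the terms with given $a_0,b_0$ contribute at most
$$\frac{XR\,\tau(r_0)}{R_0M_1\sqrt{a_0b_0}}\sum_{k\ne0}\gcd(d(k),r_0)\,|U_k|,\tag{4.3}$$
where
$$U_k=\sum_{(a_1b_1,R_0s(k))=1}\frac{\mu^2(a_1b_1)\chi_k^*(a_1)\bar\chi_k^*(b_1)}{a_1^{1/2+it_1}b_1^{1/2-it_2}}f_k(\log a_1,\log b_1),$$
$$f_k(y)=f(y_1+\log a_0,y_2+\log b_0)\,\frac{M_1}{e^{y_1+y_2}}\,\hat F\Big(\frac{\omega^{-\iota}k\sqrt X}{R_0e^{y_1+y_2}}\Big).$$
The function $f_k$ is $O((1+N(k)/K)^{-10})$ times a box weight of length $M_1$. The centre of that box does not depend on $k$.

*Terms with $\chi_k^*\ne1$.* Use $\gcd(d,r_0)\le(dr_0)^{1/2}$ and
$$U_k\ll(1+N(k)/K)^{-10}(R_0s(k))^{1/10}B^*(\chi_k^*).$$
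For $K_1\ge1$, Lemma 4 and Proposition 6 give
$$\sum_{\substack{0<N(k)\le K_1\\ \chi_k^*\ne1}}s(k)^{3/5}B^*(\chi_k^*)\ll\mathfrak L\,T^{19}(\log Q_0)^\varepsilon K_1(1+K_1/Q_0)^2 .$$
Also $1+K_1/Q_0\le R^2(1+K_1/K)$. Summing over dyadic $K_1$, these terms contribute to (4.3)
$$\ll R^7\,\mathfrak L\,T^{19}(\log Q_0)^\varepsilon M\cdot\frac{\tau(r_0)r_0^{8/5}}{(a_0b_0)^{3/2}} .$$

*Terms with $\chi_k^*=1$.* Here $k=\pm(\sqrt{-3})^jdn_3^3$. So the sum of $\gcd(d,r_0)$ over such $k$ with $N(k)\le K_1$ is $\ll\tau(r_0)K_1^{1/2}$. Trivially $U_k\ll M_1^{1/2}(1+N(k)/K)^{-10}$. These terms contribute
$$\ll R\sqrt{XM}\cdot\frac{\tau(r_0)^2}{a_0b_0}.$$

Finally sum over $a_0,b_0$. Since $r_0^2\mid a_0b_0$, in both sums the Euler factor at $p\nmid R$ is $1+O(p^{-7/5})$. The product of the factors at $p\mid R$ is $O(R)$. ∎

## 5. Proof of Theorem 3

We show that
$$\mathfrak L(Q_0)\ll(\log Q_0)^\varepsilon.\tag{5.1}$$
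Theorem 3 follows on taking $Y=Q_0=Q$ in (2.7). Write
$$T=\langle t\rangle,\quad \Lambda=(\log Q_0)^\varepsilon,\quad\Pi=1+\frac Y{Q_0},\quad\Theta=1+\frac{e^{2x}}{YT},\quad P=P_0\Pi^{1/2}T^8\Theta^2,$$
where $P_0\ge5$ will be chosen in terms of $Q_0$ alone.

**Enlarging the family.** Let $\chi=\xi^\iota\chi_n\in\mathcal C$ have $q\le Y$, with $N(n)$ squarefree, and let $p\in(P,2P]$ be prime. By (2.1), $\xi^\iota\chi_{pn}(a)=\chi(a)\mathbf 1_{p\nmid a}$. Hence
$$|S(\chi;x,t)|^2\le2|S(\xi^\iota\chi_{pn};x,t)|^2+\frac2p|S(\chi;x-\log p,t)|^2 .$$
The map $(p,n)\mapsto pn$ is injective, since $n$ has no rational prime divisor. Average over $p$ and put $X=YP^2$. By positivity and (2.7),
$$\sum_{q\le Y}|S(\chi;x,t)|^2\ll\frac{\log P}P\sum_\iota\sum_{n\text{ primary}}|S(\xi^\iota\chi_n;x,t)|^2e^{-N(n)/X}+\frac{\mathfrak LY\Pi T^{16}}P .$$

Apply Proposition 7 with $R=9$ and $M=e^{2x}\le YT\Theta$. The choice of $P$ ensures $M^2\le XQ_0$. The mean of $\chi_n(a)\bar\chi_n(b)$ over primary $n$ vanishes unless $a$ and $b$ have the same cubefree part $c$. So the mean in the main term is
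$$\ll e^{-x}\sum_{c\le e^{x+1}}(e^x/c)^{2/3}\ll1 .$$
The sum over $n$ is therefore $\ll X+\mathfrak L\Lambda T^{20}Y\Theta$. Since $(\log P)/P\ll P^{-1/2}$, we obtain
$$\sum_{q\le Y}|S(\chi;x,t)|^2\ll\mathfrak K\,Y\Pi T^{16}\Theta^4,\qquad\mathfrak K:=P_0^2+P_0^{-1/2}\Lambda\mathfrak L .\tag{5.2}$$

**Removing $\Theta$.** If $e^{2x}\le YT$ then $\Theta\le2$. Suppose instead that $e^{2x}>YT$, and restrict to $Y/2<q\le Y$. Put
$$\tilde G(z)=\int G(y)e^{yz}dy,\qquad\gamma(s)=\pi^{s-1/2}\frac{\Gamma((1-s)/2)}{\Gamma(s/2)}.$$
Mellin inversion and the functional equation give $|S(\chi;x,t)|=|\sum_a\bar\chi(a)a^{-1/2+it}f(\log a)|$, where
$$f(y)=\frac1{2\pi i}\int_{(-1)}\gamma(\tfrac12+it+z)\tilde G(z)e^{z(x+y-\log q)}dz .$$
Let $x^*=\log(YT)-x$. Move the line to $\Re z=1/4$ or to $\Re z=-10$. Stirling's formula gives
$$\|f\|_y\ll\min\big(e^{(y-x^*)/4},\,e^{-10(y-x^*)}\big).$$

Now apply (2.4), Minkowski's inequality and (5.2). Since $e^{2x^*}<YT$, the value of $\Theta$ at the point $(y,\theta-t)$ is at most $1+e^{2(y-x^*)}\langle\theta\rangle$. The integrals over $y$ and $\theta$ thus converge. In both cases we get
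$$\sum_{Y/2<q\le Y}|S(\chi;x,t)|^2\ll\mathfrak K\,Y\Pi T^{16}.$$

Sum this over dyadic ranges. The minimality of $\mathfrak L$ gives
$$\mathfrak L\le C\big(P_0^2+P_0^{-1/2}\Lambda\mathfrak L\big)$$
with $C=C(\varepsilon)\ge2$. Choose $P_0=(2C\Lambda)^2$. Since $\mathfrak L$ is finite, it follows that $\mathfrak L\ll\Lambda^4$. This proves (5.1). ∎

## 6. Comparison with a random model

By linearity we may assume from now on that $W\ge0$ and $W\neq0$. Let $Q$ be large, and write
$$\mathbb A[\alpha]=\Big(\kappa Q\int W\Big)^{-1}\sum_{\chi\in\mathcal F}\alpha(\chi)W(q/Q).$$
Let $\mathbb X$ be a random completely multiplicative function whose values at the primes are independent. The value $\mathbb X(p)$ is $0$ with probability $1-\nu_p$, and is each cube root of unity with probability $\nu_p/3$.

**Proposition 8.** For each $\eta\in(0,\frac12)$ there is $\delta>0$ with the following property. Let $f$ be smooth on $\mathbb R^2$, with derivatives of orders $0$ to $100$ of size $O(1)$. Suppose $f(\log a,\log b)=0$ for all positive integers with $ab>M$, where $1\le M\le Q/10$. Then for all $u\in\mathbb N$,
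$$\mathbb A[\chi(u)B_f(\chi)]=\mathbb E[\mathbb X(u)B_f(\mathbb X)]+O\Big(u^8T^{19}\exp\big((\log Q)^\eta\big)(M/Q)^\delta\Big).$$

*Proof.* A partition of unity reduces the problem to $O((\log Q)^2)$ box weights of length at most $e^2M$. Take $X=Q_0=Q$ and $Z=(Q/M)^{1/68}$. The sum over $\mathcal F$ is half the sum over primary $n$, weighted by
$$\mu^2(N(n))=\sum_{r^2\mid N(n)}\mu(r).$$

*Terms with $r>Z$.* A squarefree $r$ with $r^2\mid N(n)$ divides $s(n)l(n)$. So the number of such $r>Z$ is $\ll Z^{-\eta/6}(s(n)l(n))^{\eta/3}$. If $\chi_n^*\ne1$, then $|B_f(\chi_n)|\le s(n)^{1/10}B^*(\chi_n^*)$ by (2.2). By Lemma 4, Proposition 6 and (5.1), these $n$ contribute
$$\ll QT^{19}Z^{-\eta/6}\exp\big(O((\log Q)^{2\eta/3})\big).$$
The remaining $n$ have the form $\pm dn_3^3$. They contribute $\ll M^{1/2}\sum\tau(dN(n_3))\ll\sqrt{QM}\log Q$.

*Terms with $r\le Z$.* Here $3\nmid r$. Apply Proposition 7 with
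$$\Phi(n)=\mathbf 1_{n\text{ primary}}\mathbf 1_{r^2\mid N(n)}\chi_n(u),\qquad R=9ur^2,\qquad F(z)=W(|z|^2).$$
The errors total $\ll u^8Z^{17}T^{19}\sqrt{QM}\log Q$.

The mean of $\Phi(n)\chi_n(ab^2)$ factors over the primes. It vanishes unless $uab^2$ is a cube prime to $r$. Its modulus is at most $\prod_{p\mid r}3p^{-2}\ll r^{-3/2}$. An Euler product bound gives
$$\sum_{a,b\le8Q,\ uab^2\text{ a cube}}(ab)^{-1/2}\ll u\log Q .$$
So extending the main terms to all $r$ costs $O(uQZ^{-1/2}\log Q)$.

For $p\ne3$, let $\varrho_p$ be the density of $n$ with $p^2\nmid N(n)$. It equals $(1-1/p)^2(1+2/p)$ for split $p$, and $1-p^{-2}$ for inert $p$. In both cases the density of $n$ prime to $p$ is $\nu_p\varrho_p$. The completed sum over $r$ therefore attaches to $(a,b)$ the coefficient
$$\frac12\,Q\hat F(0)\cdot\frac29\prod_{p\ne3}\varrho_p\cdot\mathbb E\,\mathbb X(uab^2)=\kappa Q\Big(\int W\Big)\,\mathbb E\,\mathbb X(uab^2).$$
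Here we used $\hat F(0)=\frac{2\pi}{\sqrt3}\int W$ and $\prod_{p\ne3}(1-p^{-2})=27/(4\pi^2)$. Collecting the errors completes the proof. ∎

Taking $f$ supported near the origin gives, for some $\delta>0$,
$$\mathbb A[\chi(u)]=\mathbb E\,\mathbb X(u)+O(u^8Q^{-\delta}).\tag{6.1}$$

## 7. Blocks twisted by short Euler products

We split the approximate functional equation into blocks. The further a block lies from the end of the sum, the longer the twists that Proposition 8 allows.

Fix a large integer $J$, on which implied constants may now depend. Put
$$H=(\log Q)^{1/J},\qquad\ell=2\lceil H^{1/2}\rceil,\qquad x_0=\tfrac12\log Q,\qquad y_j=\exp(H^{j-2})\quad(2\le j\le J).$$
We always use Proposition 8 with $\eta=1/(2J)$.

The approximate functional equation [IK, Theorem 5.3] gives
$$|L(\tfrac12+it,\chi)|\le2\Big|\sum_a\frac{\chi(a)}{a^{1/2+it}}V_t\Big(\frac a{\sqrt q}\Big)\Big|,\quad V_t(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac{it+z}2)}{\Gamma(\frac14+\frac{it}2)}\frac{e^{z^2}}{(x\sqrt\pi)^{z}}\frac{dz}z .$$
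Shifting the contour shows that, for each $k\ge0$,
$$(x\partial_x)^kV_t(x)\ll\langle t\rangle/x,\qquad(x\partial_x)^k(V_t(x)-1)\ll x^{1/4}.$$

Fix a smooth $v$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Define
$$w_1(y)=V_t\Big(\frac{e^y}{\sqrt q}\Big)-1+v\Big(\frac{x_0-y}H\Big),\qquad w_j(y)=v\Big(\frac{x_0-y}{H^j}\Big)-v\Big(\frac{x_0-y}{H^{j-1}}\Big)\quad(2\le j\le J),$$
and put $L_j(\chi,t)=\sum_a\chi(a)a^{-1/2-it}w_j(\log a)$. The weights add up to $V_t(e^y/\sqrt q)$ for $y\ge0$. Hence
$$|L(\tfrac12+it,\chi)|\le2\sum_{j=1}^J|L_j(\chi,t)|.\tag{7.1}$$
For $q\asymp Q$, the function $\|w_1\|_y$ has a majorant independent of $q$ whose integral is $O(\langle t\rangle H)$. So (2.4) and Theorem 3 give
$$\mathbb A|L_1(\chi,t)|^2\ll\langle t\rangle^{18}H^3 .\tag{7.2}$$

Let $E_\ell(x)=\sum_{k\le\ell}x^k/k!$. Since $\ell$ is even, the derivative of $E_\ell(x)E_\ell(-x)$ is $\frac{x^\ell}{\ell!}(E_\ell(x)-E_\ell(-x))$. This is non-negative for $x\ge0$. It follows that, for all real $x$,
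$$E_\ell(x)E_\ell(-x)\ge1,\qquad E_\ell(x)\ge\min(1,e^x).\tag{7.3}$$
Bounding the tail of the exponential series gives
$$E_\ell(x)\le e^x+2^{-\ell}(e^{2x}+e^{-2x}).\tag{7.4}$$
We also use the standard estimate, valid for $y\ge e$,
$$\sum_{p\le y}\frac{\cos(\theta\log p)}p\ \begin{cases}=\log\min(\log y,|\theta|^{-1})+O(1),&|\theta|\le2,\\ \le\log\log(2+|\theta|)+O(1),&|\theta|>2.\end{cases}\tag{7.5}$$

**Proposition 9.** Let $2\le j\le J$. Let $P(\chi)=2\Re\sum_{p\le y_j}\beta_p\chi(p)p^{-1/2}$, where $|\beta_p|\le2$. Then
$$\mathbb A\big[|L_j(\chi,t)|^2E_\ell(P(\chi))\big]\ll\langle t\rangle^{19}H^5\,\Omega,\qquad\Omega=\exp\Big(\sum_{p\le y_j}\frac{|p^{-it}+\beta_p|^2}p\Big).$$

*Proof.* Write $y=y_j$. Since $\bar\chi(p)=\chi(p^2)$, we can expand $E_\ell(P(\chi))=\sum_uc_u\chi(u)$, with $u\le y^{2\ell}$ and $\sum|c_u|\le(5y)^\ell$. The same identity holds for $\mathbb X$.

The square $|L_j|^2$ has the form (2.5), with $M=Q\exp(-2H^{j-1})$. By Proposition 8, we may replace $\mathbb A$ by $\mathbb E$ with an error
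$$\ll\langle t\rangle^{19}\exp\big(O(\ell H^{j-2})+H^{1/2}-2\delta H^{j-1}\big)\ll\langle t\rangle^{19}.$$
By (7.4), and since $2^{-\ell}$ is smaller than any power of $1/\log Q$, it now suffices to prove
$$\mathbb E\big[|L_j(\mathbb X,t)|^2e^{P(\mathbb X)}\big]\ll H^5\Omega\qquad\text{whenever }|\beta_p|\le4.$$

Put $\mathbb L(t)=\prod_{p\le Q}(1-\mathbb X(p)p^{-1/2-it})^{-1}$ and $\hat w(\theta)=\int w_j(z)e^{i\theta z}dz$. Then
$$L_j(\mathbb X,t)=\frac1{2\pi}\int\hat w(\theta)\mathbb L(t+\theta)\,d\theta,\qquad\hat w(\theta)\ll_AH^j(1+H^{j-1}|\theta|)^{-A}.$$
We have $\mathbb E\,\mathbb X(p)=\mathbb E\,\mathbb X(p)^2=0$ and $\mathbb E|\mathbb X(p)|^2=1+O(1/p)$. Set $\beta_p=0$ for $p>y$. Independence gives
$$\mathbb E\big[\mathbb L(t+\theta)\overline{\mathbb L(t+\theta')}e^{P}\big]=\prod_{p\le Q}\Big(1+\frac{(p^{-i(t+\theta)}+\beta_p)\overline{(p^{-i(t+\theta')}+\beta_p)}}p+O(p^{-3/2})\Big).\tag{7.6}$$
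This is always $\ll(\log Q)^{25}$. So the region $\max(|\theta|,|\theta'|)>1/\log y=H^{2-j}$ contributes $O(1)$, on taking $A$ large in terms of $J$.

In the remaining region, the factors with $p\le y$ have product $\ll\Omega$, because $\sum_{p\le y}(\log p)/p\ll\log y$. By (7.5), the other factors have product $\ll\min(\log Q,|\theta-\theta'|^{-1})/\log y$. Integration gives
$$\ll\Omega\,H^{2j}(\log y)^{-2}\log\log Q\ll H^5\Omega .\qquad∎$$

## 8. Proof of Theorem 1

We first show that
$$\mathbb A\big|L(\tfrac12+it,\chi)L(\tfrac12-it,\chi)\big|\ll\langle t\rangle^{20}(1+|t|^{-1/2})H^5(\log Q)^{1/2}.\tag{8.1}$$
By (7.1) and the symmetry $t\mapsto-t$, it suffices to bound $\mathbb A|L_j(\chi,t)L_k(\chi,-t)|$ for $j\le k$. If $j=1$, use Cauchy–Schwarz, (7.2), and Proposition 9 with all $\beta_p=0$.

If $j\ge2$, take $\beta_p=i\sin(t\log p)$ for $p\le y_j$, and $\beta_p=0$ for larger $p$. For $p\le y_j$ we then have
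$$p^{-it}+\beta_p=p^{it}-\beta_p=\cos(t\log p).$$
By (7.3), Cauchy–Schwarz and Proposition 9,
$$\begin{aligned}\mathbb A|L_j(\chi,t)L_k(\chi,-t)|&\le\mathbb A\big[|L_j(\chi,t)|^2E_\ell(P)\big]^{1/2}\,\mathbb A\big[|L_k(\chi,-t)|^2E_\ell(-P)\big]^{1/2}\\&\ll\langle t\rangle^{19}H^5\Big(\frac{\log y_k}{\log y_j}\Big)^{1/2}\exp\Big(\sum_{p\le y_j}\frac{\cos^2(t\log p)}p\Big).\end{aligned}$$
By (7.5), the exponential is $\ll(\log y_j)^{1/2}\langle t\rangle(1+|t|^{-1/2})$. This proves (8.1).

The product $L(s,\chi)L(s,\bar\chi)$ has root number 1. Hence
$$|L(\tfrac12,\chi)|^2=\frac1{\pi i}\int_{(1)}L(\tfrac12+z,\chi)L(\tfrac12+z,\bar\chi)\Big(\frac q\pi\Big)^z\frac{\Gamma(\frac14+\frac z2)^2}{\Gamma(\frac14)^2}\frac{dz}z .$$
Put $U=Qe^{-H}$ and $\tilde v(z)=\int_0^\infty v(x)x^{z-1}dx$. The function $z\tilde v(z)$ is entire, equals 1 at $z=0$, and decays rapidly on vertical lines. Define
$$D(\chi)=2\sum_{a,b}\frac{\chi(a)\bar\chi(b)}{\sqrt{ab}}v\Big(\frac{ab}U\Big)=\frac1{\pi i}\int_{(1)}L(\tfrac12+z,\chi)L(\tfrac12+z,\bar\chi)U^z\tilde v(z)\,dz .$$
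The difference of the two kernels is holomorphic at $z=0$. For $q\asymp Q$ it is $O(H\langle t\rangle^{-30})$ at $z=it$. Move the contour to $\Re z=0$ and apply (8.1). This gives
$$\mathbb A|L(\tfrac12,\chi)|^2=\mathbb A[D]+O\big(H^6(\log Q)^{1/2}\big).$$

Proposition 8 with $M=2U$ gives $\mathbb A[D]=\mathbb E\,D(\mathbb X)+O(1)$. Writing $x_p=p^{-1/2-z}$, we have
$$\sum_{a,b}\frac{\mathbb E\,\mathbb X(ab^2)}{(ab)^{1/2+z}}=\prod_p\Big(1-\nu_p+\frac{\nu_p(1+x_p^3)}{(1-x_p^2)(1-x_p^3)}\Big)=\zeta(1+2z)Z_0(z).$$
The product $Z_0$ converges absolutely for $\Re z>-1/6$, and $Z_0(0)=\mathfrak a$. Moving the contour to $\Re z=-1/10$ gives
$$\mathbb E\,D(\mathbb X)=\mathfrak a\log U+O(1)=\mathfrak a\log Q+O(H).$$
Taking $J>6/\varepsilon$ completes the proof. ∎

## 9. Proof of Theorem 2

Take $W$ supported in $(1/2,1)$.

**Lemma 10.** There is $\delta>0$ such that, for all $u\in\mathbb N$,
$$\mathbb A[\chi(u)L(\tfrac12,\chi)]=\mathbb E[\mathbb X(u)\mathbb L(0)]+O(u^8Q^{-\delta}).$$

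*Proof.* Let $A=Q^{9/10}$, and let $g(\chi)$ be the Gauss sum. By [IK, Theorem 5.3],
$$L(\tfrac12,\chi)=\sum_a\frac{\chi(a)}{\sqrt a}V_0\Big(\frac aA\Big)+\frac{g(\chi)}{\sqrt q}\sum_b\frac{\bar\chi(b)}{\sqrt b}V_0\Big(\frac{bA}q\Big).$$
The function $V_0$ and its derivatives decay rapidly.

For $m\in\mathbb N$ and smooth $w$ supported in $[1/2,1]$, [BY, Lemma 3.2] gives
$$\sum_{\chi\in\mathcal F}\frac{g(\chi)}{\sqrt q}\bar\chi(m)w(q/Q)\ll Q^{5/6+\varepsilon}m^{1/3}.$$
That lemma is proved by Mellin inversion, and its constant depends only on bounds for finitely many derivatives of $w$. Taking $m=bu^2$, the second sum contributes $O(u^{2/3}Q^{-1/12+\varepsilon})$ to the average.

Truncate the first sum smoothly at $Q^{19/20}$, with negligible error. Apply Proposition 8 with a weight that forces $b=1$. Up to an acceptable error we obtain
$$\sum_a\mathbb E\,\mathbb X(ua)\,a^{-1/2}V_0(a/A).$$
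Only $a=u'c^3$ contribute, where $u'$ is the cubefree part of $u^2$. Since $V_0(x)=1+O(\min(1,x^{1/4}))$, this sum differs from $\mathbb E[\mathbb X(u)\mathbb L(0)]$ by
$$\ll\sum_c(u'c^3)^{-1/2}(u'c^3/A)^{1/10}\ll A^{-1/10}.\qquad∎$$

We use a bounded mollifier. Put $y_1=1$, and define $\Delta=(\Delta_2,\dots,\Delta_J)\in\mathbb C^{J-1}$ by
$$\Delta_j(\chi)=-\sum_{y_{j-1}<p\le y_j}\log\Big(1-\frac{\chi(p)}{\sqrt p}\Big).$$
Let
$$\Psi(z)=\exp\Big(-\sum_{j=2}^Jz_j-\frac{|z|^2}J\Big),\qquad\mathcal M(\chi)=\Psi(\Delta(\chi)).$$

**The mollified second moment.** Because of the Gaussian factor, both $\Psi(z)$ and $\Psi(z)e^{z_2+\dots+z_j}$ are bounded, for each $j$. Since $\Re\chi(p)^2=\Re\chi(p)$, we have
$$-2\Re(\Delta_2+\dots+\Delta_j)=P_j(\chi)+O(1).$$
Here $P_j$ is the sum in Proposition 9 with $\beta_p=-1-1/(2\sqrt p)$. By (7.3),
$$|\mathcal M|^2\ll\min(1,e^{P_j})\le E_\ell(P_j).$$
For these $\beta_p$ and $t=0$ we have $\Omega\ll1$. So (7.1), (7.2) and Proposition 9 give
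$$\mathbb A|L(\tfrac12,\chi)\mathcal M(\chi)|^2\ll H^5.\tag{9.1}$$

**The mollified first moment.** The function $\Psi$ is a fixed Schwartz function on $\mathbb R^{2J-2}$. Write $\Psi(z)=\int\hat\Psi(\lambda)e^{i\lambda\cdot z}d\lambda$, and define the polynomial
$$\Psi_\ell(z)=\int_{|\lambda|\le\ell^{1/4}}\hat\Psi(\lambda)E_{\ell-1}(i\lambda\cdot z)\,d\lambda .$$
The rapid decay of $\hat\Psi$ and Taylor's theorem give
$$|\Psi(z)-\Psi_\ell(z)|\ll(\log Q)^{-5}+\frac{(\ell^{1/4}|z|)^\ell}{\ell!}.\tag{9.2}$$

On the set $\{0,1,\omega,\omega^2\}$, the function $\log(1-z/\sqrt p)$ is a combination of $z,z^2,z^3$ with bounded coefficients. So is its complex conjugate. Also $\ell\log y_J=o(\log Q)$. Hence both $\Psi_\ell(\Delta(\chi))$ and $|\Delta(\chi)|^{2\ell}$ have the form
$$\sum_uc_u\chi(u),\qquad u\le Q^{o(1)},\quad\sum_u|c_u|\le Q^{o(1)}.\tag{9.3}$$
The same expansions hold for $\mathbb X$.

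Each real coordinate of $\Delta(\mathbb X)$ has mean $O(1)$ and is a sum of independent terms of size $O(p^{-1/2})$. Hoeffding's inequality gives
$$\mathbb E|\Delta|^{2\ell}\le(C\ell\log\log Q)^\ell .$$
By (6.1) and (9.3), the same bound holds for $\mathbb A$, after enlarging $C$. Now (9.2) and $\ell!\ge(\ell/e)^\ell$ show that $|\Psi(\Delta)-\Psi_\ell(\Delta)|^2$ has mean $O((\log Q)^{-10})$, under both $\mathbb A$ and $\mathbb E$.

We have $\mathbb A|L(\frac12,\chi)|^2\ll\log Q$ by Theorem 1, and $\mathbb E|\mathbb L(0)|^2\ll\log Q$ by (7.6). Use Cauchy–Schwarz to replace $\Psi$ by $\Psi_\ell$, apply Lemma 10 with (9.3), and then replace $\Psi_\ell$ by $\Psi$ in the model. This gives
$$\mathbb A[L(\tfrac12,\chi)\mathcal M(\chi)]=\mathbb E[\mathbb L(0)\mathcal M(\mathbb X)]+O((\log Q)^{-4}).$$

In the model, the mollifier cancels the Euler factors at $p\le y_J$ exactly. By independence and Jensen's inequality,
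$$\mathbb E[\mathbb L(0)\mathcal M]=\mathbb E\big[e^{-|\Delta|^2/J}\big]\prod_{y_J<p\le Q}\Big(1+\frac{\nu_p}{p^{3/2}-1}\Big)\ge\exp\Big(-\frac{\mathbb E|\Delta|^2}J\Big).$$
Since $\mathbb E|\Delta|^2\le\log\log Q+O(1)$, we conclude that
$$\big|\mathbb A[L(\tfrac12,\chi)\mathcal M(\chi)]\big|\gg(\log Q)^{-1/J}.\tag{9.4}$$

Finally, (9.1), (9.4) and Cauchy–Schwarz give
$$\mathbb A[\mathbf 1_{L(1/2,\chi)\ne0}]\gg(\log Q)^{-7/J}.$$
Taking $J>7/\varepsilon$ proves Theorem 2. ∎

## References

[BY] S. Baier and M. P. Young, *Mean values with cubic characters*, J. Number Theory 130 (2010), 879–903; arXiv:0804.2233.

[DDDS] C. David, A. de Faveri, A. Dunn and J. Stucky, *Non-vanishing for cubic Hecke L-functions*, arXiv:2410.03048.

[dF] A. de Faveri, *Optimal large sieve for fixed order characters*, arXiv:2610.04045.

[DIPP] A. Diaconu, B. Ion, V. Paşol and A. A. Popa, *On the second moment and non-vanishing of central values of Hecke L-functions of r-th order characters*, arXiv:2607.27131.

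[GR] S. Goel and A. Ray, *The second moment of cubic Dirichlet L-functions over function fields*, arXiv:2505.12015.

[GZ] P. Gao and L. Zhao, *Bounds for moments of cubic and quartic Dirichlet L-functions*, arXiv:2104.09909.

[H1] Z. Hong, *A secondary term in the first moment of cubic L-functions over function fields*, arXiv:2610.33505.

[H2] Z. Hong, *A secondary term in the first moment of primitive cubic Dirichlet L-functions*, arXiv:2611.01451.

[HB] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995), 235–275.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, American Mathematical Society, 2004.

[Li] X. Li, *Moments of quadratic twists of modular L-functions*, Invent. Math. 237 (2024), 697–733.

[Mo] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227, Springer, 1971.

[MV] H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I*, Cambridge University Press, 2007.

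[RS] M. Radziwiłł and K. Soundararajan, *Moments and distribution of central L-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015), 1029–1068.

[SY] K. Soundararajan and M. P. Young, *The second moment of quadratic twists of modular L-functions*, J. Eur. Math. Soc. 12 (2010), 1097–1116.
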